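\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Le}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Mat}{\R^{N\times d}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dashint}{-\!\!\!\!\!\!\int}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Gradient regularity beyond the Uhlenbeck structure]{Everywhere gradient regularity for non-diagonal elliptic systems beyond the Uhlenbeck structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

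\begin{abstract}
We give a structural condition on elliptic systems with $p$-growth under which every weak solution has a H\"older continuous gradient and the gradient $L^q$ estimates hold for all $q\in(p,\infty)$. There is no restriction on the dimension, the number of equations or the ellipticity ratio. The condition contains Uhlenbeck's. It also covers non-diagonal systems whose matrix coefficients depend on a smooth uniformly convex norm of the gradient. For every $p\ne2$ it yields a one-parameter family of convex, isotropic, $p$-homogeneous integrands which are not functions of the modulus and whose minimizers are everywhere regular. The associated norms come arbitrarily close to the operator norm. For two equations in dimension $d\ge3$ we show that the condition is necessary for a gradient maximum principle, up to the strictness of one inequality, and we determine the form of the homogeneous integrands with splitting structure that admit such a principle.
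\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open, $d\ge2$, $N\ge1$ and $p\in(1,\infty)$. We study weak solutions $v\in W^{1,p}_{loc}(\Omega;\R^N)$ of the system
\begin{equation}\label{eqn}
-\diver\cA(x,\nabla v)=-\diver G\quad\text{in }\Omega,
\end{equation}
where $\cA:\Omega\times\Mat\to\Mat$ is a Carath\'eodory map with $(p-1)$-growth. We ask for which operators the estimate
\begin{equation}\label{dream}
\dashint_B|\nabla v|^q\le C\bigg[1+\dashint_{4B}|G|^{\frac q{p-1}}+\Big(\dashint_{4B}|\nabla v|^p\Big)^{\frac qp}\bigg]
\end{equation}
holds on small balls $B$ for every $q\in(p,\infty)$. By the comparison method of \cite{Iw,CP}, this depends on the regularity of solutions to the frozen system
\begin{equation}\label{sys}
\diver\cB(\nabla u)=0 .
\end{equation}

If $d\ge3$, uniform $p$-ellipticity gives \eqref{dream} for $q$ up to $dp/(d-2)$, see \cite{KM}, but solutions of \eqref{sys} can have discontinuous or unbounded gradients \cite{Ne,SY}. Bul\'\i\v cek and Frehse \cite{BF} proved H\"older continuity of $u$ itself for potential operators which satisfy the splitting condition $\cB(\eta)=A(\eta)\eta\,b$, where $A$ is a symmetric $N\times N$ matrix and $b$ is a fixed symmetric $d\times d$ matrix. From this, Bul\'\i\v cek, Kalousek, Kaplick\'y and M\'acha \cite{BKKM} derived \eqref{dream} for $q<p+2/(1-\alpha)$, with $\alpha$ the H\"older exponent of $u$. Their stated aim, which we take up, is to find structures more general than Uhlenbeck's that enlarge the range of $q$.

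Uhlenbeck's structure is $\cB(\eta)=a(|\eta|)\eta$ with scalar $a$. It gives $\nabla u\in C^{0,\alpha}_{loc}$ and hence all $q<\infty$, see \cite{Uh,To,DSV} and, for minimal assumptions on $a$, \cite{Ok}. Gradient regularity is also known for operators close to a regular one \cite{Kosh,Koch}, and Lipschitz bounds are known under closeness at infinity \cite{CE}. Finding other structures which force everywhere regularity of the gradient is a long-standing problem, discussed in the survey \cite{Mi}. The recent paper \cite{BF25} still records the radial structure as the only known one.

We show that there are others. The idea is to impose the splitting condition on the \emph{linearized} operator, and only along the level sets of a scalar function $H$ of the gradient. This covers, for instance, the elliptic systems $\diver(A(|\nabla u|)\nabla u)=0$ with a full, possibly non-symmetric, matrix $A$. It also produces new convex integrands which have the same homogeneity and the same symmetries as $|\eta|^p$.

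\subsection{Assumptions}

A prime denotes the derivative with respect to $\eta\in\Mat$, a dot is the Euclidean product, and $\eta_l\in\R^N$ is the $l$-th column of $\eta$. Fix $0<\alpha_0\le\alpha_1$. We first consider a smooth map $\cB:\Mat\to\Mat$ with $\cB(0)=0$. For some $\delta>0$ we put $\omega=(\delta+|\eta|)^{p-2}$ and assume
\begin{equation}\label{ell}
\cB'(\eta)\xi\cdot\xi\ge\alpha_0\omega|\xi|^2,\qquad|\cB'(\eta)|\le\alpha_1\omega .
\end{equation}
The symbol of the linearization is the $N\times N$ matrix $S(\eta;\zeta)$ given by $S(\eta;\zeta)e=\big(\cB'(\eta)(e\otimes\zeta)\big)\zeta$ for $e\in\R^N$, $\zeta\in\R^d$.

Let $H$ be a continuous function, smooth on $\{H>0\}$, such that for some $\mu\in[0,\delta]$
\begin{equation}\label{H}
\alpha_0(\mu+|\eta|)\le H(\eta)\le\alpha_1(\mu+|\eta|).
\end{equation}
Our main assumption is the \emph{tangential splitting condition}: on $\{H>0\}$ there are smooth functions $A(\eta)\in\R^{N\times N}$, $b(\eta)\in\R^{d\times d}_{sym}$ and $k(\eta)\in\Mat$ with
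\begin{equation}\label{split}
S(\eta;\zeta)=(b\zeta\cdot\zeta)\,A+(k\zeta)\otimes(H'\zeta)\qquad\text{for all }\zeta\in\R^d .
\end{equation}
They are subject to the scale invariant bounds
\begin{equation}\label{bounds}
\begin{gathered}
Ae\cdot e\ge\alpha_0\omega|e|^2,\qquad |A|+|k|+H\big(|A'|+|k'|+|\cB''|\big)\le\alpha_1\omega,\\
b\zeta\cdot\zeta\ge\alpha_0|\zeta|^2,\qquad|b|+|H'|+H\big(|b'|+|H''|\big)\le\alpha_1 .
\end{gathered}
\end{equation}

We also need a convexity property of the level sets of $H$. Let $X=(X_{ij})_{i,j=1}^d$ be a symmetric array of vectors in $\R^N$, which stands for $\nabla^2u$. Let $X_l\in\Mat$ be the matrix with columns $X_{l1},\dots,X_{ld}$, and set
\[
\cQ(\eta;X)=\sum_{i,j}b_{ij}H''[X_i,X_j]-\sum_{i,j,l}(b_{ij}'\cdot X_l)(H'_l\cdot X_{ij}).
\]
We require that on $\{H>0\}$ and for all such $X$
\begin{equation}\label{curv}
H\,\cQ(\eta;X)\ge\alpha_0|X|^2-\alpha_1\sum_l(H'\cdot X_l)^2-\alpha_1\Big|\sum_{i,j}b_{ij}X_{ij}\Big|^2 .
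\end{equation}
If $b$ is a function of $H$, this follows from uniform convexity of the level sets.

An operator with properties \eqref{ell}--\eqref{curv} is called \emph{smooth admissible}. To include degenerate and singular systems, we call $\cB$ \emph{admissible} if it is a locally uniform limit of smooth admissible operators with the same $p,\alpha_0,\alpha_1$ and with parameters $\delta_n\to\delta\in[0,1]$. No potential is required. The numbers $d,N,p,\alpha_0,\alpha_1$ are called the data.

For \eqref{eqn} we assume that to each $x_0\in\Omega$ there corresponds an admissible operator $\cB_{x_0}$, with data independent of $x_0$, and that for every $\eps>0$ there are $R_\eps,C_\eps>0$ with
\begin{equation}\label{asym}
|\cA(x,\eta)-\cB_{x_0}(\eta)|\le\eps|\eta|^{p-1}+C_\eps
\end{equation}
for all $x_0$, all $\eta$ and almost all $x\in\Omega\cap B_{R_\eps}(x_0)$. As in \cite{BKKM}, this concerns only the behaviour of $\cA$ for large $\eta$ and its continuity in $x$.

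\subsection{Main results}

\begin{Thm}\label{T1}
Let $\cB$ be admissible. There are $\alpha\in(0,1)$ and $C$, depending only on the data, such that every weak solution $u\in W^{1,p}(B_{2R};\R^N)$ of \eqref{sys} belongs to $C^{1,\alpha}(B_R;\R^N)$ and
\begin{equation}\label{C1a}
\sup_{B_R}|\nabla u|+R^\alpha[\nabla u]_{C^{0,\alpha}(B_R)}\le C\Big(\delta+\dashint_{B_{2R}}|\nabla u|\Big).
\end{equation}
\end{Thm}

\begin{Thm}\label{T2}
Let $\cA$ satisfy \eqref{asym} and let $q\in(p,\infty)$. There are $R_0>0$ and $C$, depending only on the data, on $q$ and on the constants in \eqref{asym}, with the following property. If $G\in L^{q/(p-1)}_{loc}(\Omega)$ and $v\in W^{1,p}_{loc}(\Omega;\R^N)$ solves \eqref{eqn}, then \eqref{dream} holds for all balls $B$ of radius less than $R_0$ with $4B\Subset\Omega$.
\end{Thm}

The next theorem provides two families of admissible operators. To define the second one, let $\tau>-\frac12$ satisfy
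\begin{equation}\label{tau}
\tau\big(p-2(1+\tau)(1+2\tau)\big)>0 .
\end{equation}
For each $p\ne2$ these $\tau$ form a non-empty interval, independent of $d$ and $N$. Put $\sigma=\sgn\tau=\sgn(p-2)$ and $\kappa=(1+\tau/p)(1+\tau)^{-1/2}$. For $\xi\in\Mat$ with $I-\sigma\xi^T\xi>0$ let
\[
W(\xi)=\sqrt{\det(I-\sigma\xi^T\xi)},\qquad T(\xi)=\tr\big((I-\sigma\xi^T\xi)^{-1}-I\big),
\]
and let $\cR$ be the set of such $\xi$ with $|T(\xi)|\le|\tau|$. Define $F_{p,\tau}(0)=0$ and
\begin{equation}\label{F}
F_{p,\tau}(\eta)=\sigma\max\big\{t^p\big(\kappa-W(\eta/t)\big):\ t>0,\ \eta/t\in\cR\big\}\qquad(\eta\ne0).
\end{equation}
Thus $F_{p,\tau}$ is an envelope of rescaled area integrands. The area is the Euclidean one if $p<2$, and that of spacelike graphs in signature $(d,N)$ if $p>2$.

\begin{Thm}\label{T3}
{\rm(i)} Let $H$ be smooth away from the origin and satisfy \eqref{H} with $\mu=0$, together with
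\[
|H'|+H|H''|\le\alpha_1,\qquad H\,H''[\xi,\xi]\ge\alpha_0|\xi|^2-\alpha_1(H'\cdot\xi)^2 .
\]
Let $\delta\in[0,1]$. Let $\hat A:(0,\infty)\to\R^{N\times N}$ and $\hat b:(0,\infty)\to\R^{d\times d}_{sym}$ be smooth, with $\hat A(t)e\cdot e\ge\alpha_0(\delta+t)^{p-2}|e|^2$, $\hat b\ge\alpha_0I$ and
\[
t^j|\hat A^{(j)}(t)|\le\alpha_1(\delta+t)^{p-2},\qquad t^j|\hat b^{(j)}(t)|\le\alpha_1\qquad(j=0,1,2).
\]
If $\cB(\eta)=\hat A(H(\eta))\,\eta\,\hat b(H(\eta))$ satisfies \eqref{ell} for $\eta\ne0$, then $\cB$ is admissible, with constants depending only on the data.

{\rm(ii)} Under \eqref{tau}, the function $F_{p,\tau}$ is $p$-homogeneous and invariant under $O(N)\times O(d)$. Away from the origin it is positive and smooth, with positive definite Hessian. The operator $F_{p,\tau}'$ is admissible. If $N\ge2$, the level sets of $F_{p,\tau}$ are not ellipsoids. As $\tau\to\infty$, with any $p$ obeying \eqref{tau}, the norms $F_{p,\tau}^{1/p}$ converge to the operator norm.
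\end{Thm}

So all local minimizers of $\int F_{p,\tau}(\nabla u)$ are of class $C^{1,\alpha}_{loc}$, for all $d$ and $N$. The last assertion of (ii) shows that these functionals are not merely small perturbations of the $p$-Dirichlet integral.

\begin{Rem}
In (i) one may take for $H$ any norm which is smooth and has $(H^2)''>0$ away from the origin. Uhlenbeck's case is $H=|\eta|$, $\hat b=I$ and scalar $\hat A$. Part (i) also contains variational systems with non-commuting coefficients. Let $p>2$ and let $P(t)$ be smooth symmetric $N\times N$ matrices with $P\ge\alpha_0I$, $t\dot P\le P$ and $|P|+t|\dot P|+t^2|\ddot P|\le\alpha_1$. Set
\[
\hat A(t)=\int_0^ts^{p-3}P(s)\,ds,\qquad F(\eta)=\tfrac12\max_{t\ge0}\big(\hat A(t)\eta\cdot\eta-t^p/p\big).
\]
The maximum is attained at the solution $t=H(\eta)$ of $P(t)\eta\cdot\eta=t^2$, so the level sets of $H$ are ellipsoids. One has $F'=\hat A(H)\eta$, and $F''$ is $\hat A(H)$ plus a non-negative term of rank one. Hence (i) applies.
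\end{Rem}

Our last result is a converse. We say that $H$ \emph{obeys the maximum principle} in an open set $\cO\subset\Mat$ if $\max_{\overline B}H(\nabla u)=\max_{\partial B}H(\nabla u)$ for every ball $B$ and every solution $u\in C^2(\overline B)$ of \eqref{sys} with $\nabla u(\overline B)\subset\cO$. For smooth admissible operators this holds by Lemma~\ref{Lsub} below.

\begin{Thm}\label{T4}
Let $N=2$ and $d\ge3$.

{\rm(i)} Let $\cB$ and $H$ be smooth in $\cO$, with $\cB'$ positive definite and $H'$ of rank two. If $H$ obeys the maximum principle in $\cO$, then \eqref{split} holds in $\cO$ with smooth $A,b,k$, and $A$ and $b$ are positive definite. Moreover, $\cQ(\eta;X)\ge0$ whenever $\sum b_{ij}X_{ij}=0$ and $H'\cdot X_l=0$ for all $l$.

{\rm(ii)} Let $F$ be $p$-homogeneous and let $H$ be a norm. Assume that away from the origin both are smooth, with $F''>0$ and $(H^2)''>0$, and that both are invariant under $\eta\mapsto\eta R$ for $R\in O(d)$. Suppose that $H$ obeys the maximum principle for $\cB=F'$. Then, after an invertible linear change of the unknown, either $F(\eta)=|\eta|^p$, or there are $\sigma\in\{-1,1\}$ and $c,\kappa\in\R$ such that for all $\eta$ of rank two
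\[
F(\eta)=c\,t^p\Big(\kappa-\sqrt{\det(I-\sigma t^{-2}\eta^T\eta)}\Big),
\]
where $t=H(\eta)$ is a critical point of the right-hand side.
\end{Thm}

\begin{Rem}
The invariance of $F$ in (ii) is the splitting condition of \cite{BF,BKKM} with $b=I$. For two equations, envelopes of the type \eqref{F} are therefore the only members of that class, besides $|\eta|^p$, with such a maximum principle. We make no claim about the regularity of the remaining members, and we do not prove a converse for $N\ge3$.
\end{Rem}

Several ingredients are classical. Absorbing quadratic terms by passing to a high power is part of Bernstein's method \cite{LU}, and the two alternatives in Lemma~\ref{Lapriori} follow \cite{Uh}. The verification of \eqref{curv} for $F_{p,\tau}$ is modelled on the use of convex functions of the harmonic Gauss map for minimal and spacelike submanifolds \cite{RV,HJW,JX}.

Section~\ref{aux} collects standard tools. In Section~\ref{comp} we estimate the solutions of the comparison problem, and Section~\ref{p12} completes the proofs of Theorems~\ref{T1} and~\ref{T2}. Theorems~\ref{T3} and~\ref{T4} are proved in Sections~\ref{p3} and~\ref{p4}. A linearization lemma is placed in the Appendix.

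\section{Auxiliary tools and notation}\label{aux}

Positive constants $c,C$ depend only on the data unless stated otherwise. We write $\mean{\cdot}_B$ for the mean over $B$, and
\[
E(x_0,r)=\dashint_{B_r(x_0)}|\nabla u-\mean{\nabla u}_{B_r(x_0)}|^2 .
\]
Integration of \eqref{ell} along segments gives, see \cite{DE},
\begin{equation}\label{mono}
\begin{aligned}
(\cB(\eta)-\cB(\xi))\cdot(\eta-\xi)&\ge c(\delta+|\eta|+|\xi|)^{p-2}|\eta-\xi|^2,\\
|\cB(\eta)-\cB(\xi)|&\le C(\delta+|\eta|+|\xi|)^{p-2}|\eta-\xi| .
\end{aligned}
\end{equation}
These inequalities pass to the limit, so they hold for all admissible operators.

\begin{Le}\label{Lstab}
Let $\cB$ satisfy \eqref{mono} and let $\diver(\cB(\nabla w)-\cB(\nabla v))=\diver\Gamma$, where $v,w\in W^{1,p}$. Suppose that the domain is either a flat torus, or a ball on whose boundary $w=v$. Then for every $\theta\in(0,1)$
\[
\int|\nabla w-\nabla v|^p\le\theta\int(\delta+|\nabla v|)^p+C_\theta\int|\Gamma|^{p'} .
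\]
\end{Le}

\begin{proof}
If $|\eta-\xi|^p>\frac\theta2(\delta+|\xi|)^p$, then $\delta+|\eta|+|\xi|$ is comparable to $|\eta-\xi|$, with constants depending on $\theta$. Hence, for all $\eta$ and $\xi$,
\[
|\eta-\xi|^p\le\tfrac\theta2(\delta+|\xi|)^p+C_\theta(\cB(\eta)-\cB(\xi))\cdot(\eta-\xi).
\]
Now test the equation with $w-v$ and use Young's inequality.
\end{proof}

We use two facts of De Giorgi--Moser theory, see \cite[Chapter~4]{HL} and \cite[Theorem~8.18]{GT}. Let $a$ be a bounded, measurable, uniformly elliptic matrix on $B_1$, and let $z,y\ge0$ be locally Lipschitz. If $\diver(a\nabla z)\ge-\Lambda z$ with a constant $\Lambda\ge0$, then for every $s>0$
\begin{equation}\label{locmax}
\sup_{B_{3/4}}z\le C_{s,\Lambda}\Big(\int_{B_1}z^s\Big)^{1/s}.
\end{equation}
If $\diver(a\nabla y)\le0$, then for every $\nu>0$
\begin{equation}\label{harnack}
\int_{B_{1/2}}y\le C\inf_{B_{1/4}}y,\qquad\int_{B_{1/2}}|\nabla\log(y+\nu)|^2\le C .
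\end{equation}

Finally, for $M>0$ the smooth admissible class is invariant under the scaling
\begin{equation}\label{scal}
\cB\mapsto M^{1-p}\cB(M\,\cdot),\qquad H\mapsto M^{-1}H(M\,\cdot),\qquad(\delta,\mu)\mapsto(\delta/M,\mu/M).
\end{equation}

\section{Comparison}\label{comp}

\subsection{Local $L^q$ regularity result}

The following form of the argument of Caffarelli and Peral \cite{CP} is a special case of \cite[Theorem~4.2.3]{Sh}.

\begin{Le}\label{LCZ}
Let $s>2$ and $C_1\ge1$. There are $\eps_0>0$ and $C$, depending only on $d,s,C_1$, with the following property. Let $w\in L^2(4B_0)$ and $g\in L^s(4B_0)$. Suppose that for every ball $B$ with $4B\subset4B_0$ there are functions $w_B,z_B\ge0$ with $|w|\le w_B+z_B$ on $2B$ and
\[
\sup_{2B}w_B^2\le C_1\dashint_{4B}(w^2+g^2),\qquad\dashint_{2B}z_B^2\le\dashint_{4B}(\eps_0w^2+g^2).
\]
Then
\[
\dashint_{B_0}|w|^s\le C\Big(\dashint_{4B_0}w^2\Big)^{s/2}+C\dashint_{4B_0}|g|^s .
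\]
\end{Le}

\subsection{Comparison problem and its estimates}

\subsubsection{The comparison problem}

Let $v$ solve \eqref{eqn} and let $B\Subset\Omega$ be a ball centred at $x_0$. By \eqref{mono} and the theory of monotone operators, there is a unique $u\in v+W^{1,p}_0(B;\R^N)$ with $\diver\cB_{x_0}(\nabla u)=0$ in $B$.

\begin{Le}\label{Lcomp}
Assume \eqref{asym}. For every $\theta\in(0,1)$ there are $R_\theta$ and $C_\theta$ such that, if the radius of $B$ is less than $R_\theta$, then
\[
\dashint_B|\nabla u-\nabla v|^p\le\theta\dashint_B|\nabla v|^p+C_\theta\dashint_B(1+|G|^{p'}).
\]
\end{Le}

\begin{proof}
Apply Lemma~\ref{Lstab} with $2^{-p-1}\theta$ in place of $\theta$ and with $\Gamma=\cA(x,\nabla v)-\cB_{x_0}(\nabla v)-G$. Then choose $\eps$ in \eqref{asym} small.
\end{proof}

In the rest of this section $\cB$ is smooth admissible. The constants in Lemmas~\ref{Lsub} and~\ref{Lapriori} do not depend on $\delta$ and $\mu$.

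\subsubsection{A scalar inequality}

\begin{Le}\label{Lsub}
The matrix $a=b+\sym\big((H')^TA^{-1}k\big)$ satisfies $cI\le a\le CI$. There is $K\ge3$, depending only on the data, such that the following holds. If $w$ is smooth, $f=\diver\cB(\nabla w)$ and $\lambda=H(\nabla w)$, then
\begin{equation}\label{sub}
\diver\big(a(\nabla w)\nabla\lambda^K\big)\ge c\lambda^{K-2}|\nabla^2w|^2-C\Big(\frac{\lambda^{K-1}|\nabla f|}\omega+\frac{\lambda^{K-2}|f|^2}{\omega^2}\Big).
\end{equation}
Here $\omega$ is evaluated at $\nabla w$, and we set $a(0)=I$ if $\mu=0$.
\end{Le}

\begin{proof}
By \eqref{bounds} we have $|a|+H|a'|\le C$. The formula for the determinant of a rank one perturbation, applied to \eqref{split}, gives
\begin{equation}\label{det}
\det S(\eta;\zeta)=\det A\;(b\zeta\cdot\zeta)^{N-1}\,(a\zeta\cdot\zeta).
\end{equation}
A real $N\times N$ matrix whose quadratic form is at least $m|e|^2$, with $m>0$, has determinant at least $m^N$. So \eqref{ell} and \eqref{bounds} imply $\det S\ge(\alpha_0\omega|\zeta|^2)^N$ and $0<\det A\le C\omega^N$. Hence $a\ge cI$.

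On $\{\lambda>0\}$, condition \eqref{split} turns the equation into
\begin{equation}\label{nondiv}
\sum_{i,j}b_{ij}\partial_{ij}w+A^{-1}k\,\nabla\lambda=A^{-1}f .
\end{equation}
Apply $\partial_l$, multiply by $H'_l$ and sum over $l$. With $X=\nabla^2w$ we have $H'\cdot X_l=\partial_l\lambda$ and $\sum_lH'_l\cdot\partial_{ijl}w=\partial_{ij}\lambda-H''[X_i,X_j]$. All third derivatives of $w$ thus combine into second derivatives of $\lambda$:
\begin{equation}\label{bochner}
a\cdot\nabla^2\lambda=\cQ(\nabla w;X)-\sum_lH'_l\cdot\partial_l(A^{-1}k)\nabla\lambda+\sum_lH'_l\cdot\partial_l(A^{-1}f).
\end{equation}
The first sum and the difference $\diver(a\nabla\lambda)-a\cdot\nabla^2\lambda$ are bounded by $C|X||\nabla\lambda|/\lambda$. The second sum is bounded by $C|\nabla f|/\omega+C|f||X|/(\omega\lambda)$. Also $|\sum b_{ij}X_{ij}|\le C|\nabla\lambda|+C|f|/\omega$ by \eqref{nondiv}. Using \eqref{curv} and Young's inequality we obtain
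\[
\diver(a\nabla\lambda)\ge\frac{c|X|^2-C_0|\nabla\lambda|^2}\lambda-C\Big(\frac{|\nabla f|}\omega+\frac{|f|^2}{\omega^2\lambda}\Big).
\]
Choose $K\ge3$ with $(K-1)a\ge C_0I$. Then \eqref{sub} follows on $\{\lambda>0\}$.

If $\mu=0$, the functions $H^{K-1}a_{ij}H'$ are of class $C^1$ and vanish at $\eta=0$ together with their first derivatives. So $a\nabla\lambda^K$ is of class $C^1$, and both sides of \eqref{sub} vanish on $\{\lambda=0\}$.
\end{proof}

\subsubsection{Estimates for smooth solutions}

\begin{Le}\label{Lapriori}
Estimate \eqref{C1a} holds for all smooth solutions of \eqref{sys}.
\end{Le}

\begin{proof}
Let $\lambda=H(\nabla u)$. By Lemma~\ref{Lsub} and \eqref{locmax} with $s=1/K$,
\begin{equation}\label{lip}
M_0:=\sup_{B_{3R/2}}\lambda\le C\dashint_{B_{2R}}\lambda\le C\Big(\delta+\dashint_{B_{2R}}|\nabla u|\Big).
\end{equation}
We claim that there is $\nu\in(0,1)$, depending only on the data, with the following property. If $\lambda\le M$ on $B_r(x_0)$, then
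\begin{equation}\label{alt}
\sup_{B_{r/4}(x_0)}\lambda\le(1-\nu)^{1/K}M\quad\text{or}\quad E(x_0,\rho)\le C\frac\rho rM^2\ \text{ for all }\rho\le\frac r4 .
\end{equation}

By \eqref{scal} we may take $M=r=1$ and $x_0=0$. The function $y=1-\lambda^K$ has values in $[0,1]$ and satisfies $-\diver(a\nabla y)\ge c\lambda^{K-2}|\nabla^2u|^2$. If the first alternative fails, then $\inf_{B_{1/4}}y<\nu$. By \eqref{harnack} and the Cauchy--Schwarz inequality,
\[
\int_{B_{1/2}}y\le C\nu,\qquad\int_{B_{1/2}}|\nabla y|\le C\Big(\int_{B_{1/2}}(y+\nu)^2\Big)^{1/2}\le C\sqrt\nu .
\]
Testing the inequality for $y$ with a cut-off function gives
\[
\int_{B_{1/4}}\lambda^{K-2}|\nabla^2u|^2\le C\sqrt\nu .
\]
The field $Z=\lambda^K\nabla u$ satisfies $|\nabla Z|^2\le C\lambda^{K-2}|\nabla^2u|^2$ and $|Z-\nabla u|\le Cy$. Poincar\'e's inequality for $Z$ therefore gives $E(0,\frac14)\le C\sqrt\nu$. Since $H$ is Lipschitz and $\lambda\ge1-y$, we also get $H(\mean{\nabla u}_{B_{1/4}})\ge1-C\nu^{1/4}$. For small $\nu$, Lemma~\ref{Leps} in the Appendix yields the second alternative. This proves \eqref{alt}.

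Fix $x_0\in B_R$ and put $r_j=4^{-j}R/2$ and $M_j=(1-\nu)^{j/K}M_0$. Apply \eqref{alt} with $(r,M)=(r_j,M_j)$ for $j=0,1,\dots$, and stop when the first alternative fails. Up to and including the stopping index we have $E(x_0,\rho)\le CM_j^2$ for $\rho\le r_j$. Smaller radii are covered by the second alternative. Choose $\alpha\in(0,\frac12]$ with $4^{-\alpha}\ge(1-\nu)^{1/K}$. Then $E(x_0,\rho)\le C(\rho/R)^{2\alpha}M_0^2$ for all $\rho\le R/2$. Campanato's characterization of H\"older spaces and \eqref{lip} give \eqref{C1a}.
\end{proof}

\subsubsection{Existence of smooth solutions}

The exponent $K$ may be much larger than $p$, so \eqref{sub} cannot be used directly for weak solutions. We construct smooth solutions first.

\begin{Le}\label{Lex}
Let $f$ be a smooth $\R^N$-valued function with zero mean on a flat torus. Then $\diver\cB(\nabla w)=f$ has a smooth solution.
\end{Le}

\begin{proof}
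In this proof constants may depend on $\cB$, $f$ and the torus. Let $J$ be the set of $t\in[0,1]$ for which $\diver\cB(\nabla w)=tf$ has a smooth solution with zero mean. Then $0\in J$. By \eqref{ell} and Schauder theory, the linearization at a smooth function is an isomorphism between the zero-mean subspaces of $C^{2,1/2}$ and $C^{0,1/2}$. Since $C^{2,1/2}$ solutions are smooth, $J$ is open. To see that $J$ is closed, it suffices to bound the solutions in $C^2$, because Schauder estimates then bound all higher derivatives.

Testing with $w$ bounds $\|\nabla w\|_{L^p}$. Since $\delta>0$ and $p>1$, we have $1/\omega\le C(1+\lambda)$. By \eqref{sub}, the function $z=1+\lambda^K$ satisfies $\diver(a\nabla z)\ge-Cz$. So \eqref{locmax} bounds $\|\nabla w\|_{L^\infty}$.

Suppose that there are solutions $w_n$ and points $x_n$ with $L_n=|\nabla^2w_n(x_n)|=\max|\nabla^2w_n|\to\infty$. The functions $L_n\big(w_n(x_n+x/L_n)-w_n(x_n)\big)$ have uniformly bounded first and second derivatives. They solve the same system with right-hand sides that tend to zero in $C^1$. By Schauder estimates, a subsequence converges in $C^2_{loc}(\R^d)$ to a smooth solution $w$ of \eqref{sys} with bounded gradient and $|\nabla^2w(0)|=1$. Lemma~\ref{Lapriori} with $R\to\infty$ shows that $\nabla w$ is constant, a contradiction.
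\end{proof}

\section{The proofs of Theorems \ref{T1} and \ref{T2}}\label{p12}

\begin{proof}[Proof of Theorem~\ref{T1}]
By decreasing $R$ slightly, we may assume that $u$ solves \eqref{sys} in a neighbourhood of $\overline{B_{2R}}$. Choose $\bar u\in W^{1,p}$ on a large torus with $\bar u=u$ near $\overline{B_{2R}}$. Let $\Gamma_n$ be mollifications of $\cB(\nabla\bar u)$. For large $n$ we have $\diver\Gamma_n=0$ in $B_{2R}$.

Let $\cB_n\to\cB$ be smooth admissible. Lemma~\ref{Lex} provides smooth functions $w_n$ with $\diver\cB_n(\nabla w_n)=\diver\Gamma_n$. By \eqref{mono} and dominated convergence, $\Gamma_n-\cB_n(\nabla\bar u)\to0$ in $L^{p'}$. Lemma~\ref{Lstab}, applied to $\cB_n$ with arbitrary $\theta$, shows that $\nabla w_n\to\nabla\bar u$ in $L^p$. By Lemma~\ref{Lapriori}, the functions $w_n$ satisfy \eqref{C1a} with $\delta_n$ in place of $\delta$ and with uniform constants. The estimate passes to the limit.
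\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We apply Lemma~\ref{LCZ} with $s=2q/p$ and $w=|\nabla v|^{p/2}$. Given a ball $B$, let $u$ solve the comparison problem on $4B$ and put
\[
w_B=|2\nabla u|^{p/2},\qquad z_B=|2(\nabla v-\nabla u)|^{p/2},\qquad g^2=C_\theta'(1+|G|^{p'}).
\]
If $C'_\theta$ is large and the radius of $4B$ is less than $R_\theta$, then Theorem~\ref{T1} and Lemma~\ref{Lcomp} give
\[
\sup_{2B}w_B^2\le C_1\dashint_{4B}(w^2+g^2),\qquad\dashint_{2B}z_B^2\le\dashint_{4B}(2^{p+d}\theta w^2+g^2),
\]
with $C_1$ independent of $\theta\in(0,1)$. Fix $\theta$ with $2^{p+d}\theta\le\eps_0$ and let $R_0=R_\theta/4$. The conclusion of Lemma~\ref{LCZ} is \eqref{dream}.
\end{proof}

\section{The proof of Theorem \ref{T3}}\label{p3}

\subsection{Matrix coefficients}

Write $L_t\eta=\hat A(t)\eta\hat b(t)$. Factoring $\hat b=\hat b^{1/2}\hat b^{1/2}$, we see that $L_t\xi\cdot\xi\ge\alpha_0^2(\delta+t)^{p-2}|\xi|^2$. Let $\rho\in(0,\frac12)$, and let $\Theta$ be a smooth convex function equal to $\max\{1,t\}$ for $|t-1|\ge\rho$. Put
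\[
\vartheta(t)=\eps\Theta(t/\eps),\qquad\cB_\eps(\eta)=L_{\vartheta(H(\eta))}\eta .
\]
This operator is linear near the origin, hence smooth, and $\cB_\eps\to\cB$ locally uniformly as $\eps\to0$. With $\vartheta$ and its derivative $\dot\vartheta\in[0,1]$ evaluated at $H(\eta)$,
\[
\cB_\eps'(\eta)\xi=L_\vartheta\xi+\dot\vartheta\,(H'\cdot\xi)\,\dot L_\vartheta\eta .
\]
So \eqref{split} holds with $A=\hat A(\vartheta)$, $b=\hat b(\vartheta)$ and $k=\dot\vartheta\dot L_\vartheta\eta$.

We check ellipticity. Where $|H-\eps|\ge\rho\eps$, the derivative $\cB_\eps'$ equals $L_\eps$ or $\cB'$. Elsewhere $|\vartheta-H|\le\rho\eps$, and $\cB_\eps'$ differs from the convex combination $(1-\dot\vartheta)L_H+\dot\vartheta\cB'$ by at most $C\rho(\delta+\eps)^{p-2}$. Fix $\rho$ small in terms of the data. Then \eqref{ell} and \eqref{bounds} hold with $\delta+\eps$ in place of $\delta$ and with constants independent of $\eps$.

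Since $b$ is a function of $H$, the second sum in $\cQ$ is bounded by $CH^{-1}|X|\sum_l|H'\cdot X_l|$. Diagonalizing $b$ and using the assumption on $H''$, we see that the first sum is at least $H^{-1}\big(c|X|^2-C\sum_l(H'\cdot X_l)^2\big)$. Young's inequality gives \eqref{curv}. This proves (i).

\subsection{Envelopes of area integrands}

In this subsection $F=F_{p,\tau}$, and constants may depend on $\tau$.

\subsubsection{The envelope}

For $\xi\in\cR$ set
\[
g=(I-\sigma\xi^T\xi)^{-1},\quad\tilde g=(I-\sigma\xi\xi^T)^{-1},\quad U=-\log W,\quad\Psi=U-\log\Big(1+\frac Tp\Big).
\]
Denote the eigenvalues of $g$ by $1+s_i$. Then $\sigma s_i\ge0$, $T=\sum s_i$ and $U=\frac12\sum\log(1+s_i)$. In particular $|s_i|\le|T|\le|\tau|$. The set $\cR$ is compact and star-shaped. The derivative of $s_i$ in the radial direction $\xi$ is $2s_i(1+s_i)$, so by \eqref{tau}
\begin{equation}\label{radial}
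\Psi'\cdot\xi=\sum_is_i\Big(1-\frac{2(1+s_i)}{p+T}\Big)>0\qquad\text{on }\cR\setminus\{0\}.
\end{equation}
On $\partial\cR$ we have $\prod(1+s_i)\ge1+T=1+\tau$, with equality at matrices of rank one. Thus $\Psi\ge-\log\kappa$ on $\partial\cR$, and the equality case together with \eqref{radial} shows that $-\log\kappa>\Psi(0)=0$. It follows that every ray from the origin meets
\[
\Sigma=\{\xi\in\cR:\ e^{-\Psi}=\kappa\}=\{\xi\in\cR:\ W(p+T)=p\kappa\}
\]
exactly once. Let $H$ be the $1$-homogeneous function equal to $1$ on $\Sigma$. It is continuous by compactness. By \eqref{radial} and the implicit function theorem it is smooth away from the origin, and $H'=\Psi'/(\Psi'\cdot\xi)$ on $\Sigma$.

Since $W'\cdot\xi=-WT$, we have
\begin{equation}\label{dt}
\partial_t\big[t^p(\kappa-W(\eta/t))\big]=pt^{p-1}\big(\kappa-e^{-\Psi(\eta/t)}\big).
\end{equation}
So the maximum in \eqref{F} is attained at the critical point $t=H(\eta)$. Hence $F$ is $p$-homogeneous, smooth away from the origin and invariant under $O(N)\times O(d)$. On $\Sigma$ it equals $W|T|/p>0$.

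\subsubsection{Splitting and convexity}

For a direction $D\in\Mat$ put
\[
Y=\tilde g^{1/2}Dg^{1/2},\qquad M=\xi^TY=g^{1/2}\xi^TDg^{1/2}.
\]
Then $g^{1/2}D^TDg^{1/2}=Y^TY-\sigma M^TM$. Expanding the inverse matrix gives
\begin{align*}
g'[D]&=\sigma g^{1/2}(M+M^T)g^{1/2},\\
g''[D,D]&=2g^{1/2}\big(\sigma Y^TY+MM^T+M^2+(M^T)^2\big)g^{1/2}.
\end{align*}
Since $U=\frac12\log\det g$ and $T=\tr(g-I)$, it follows that
\begin{equation}\label{deriv}
\begin{aligned}
U'\cdot D&=\sigma\tr M,&U''[D,D]&=\sigma|Y|^2+\tr M^2,\\
T'\cdot D&=2\sigma\tr(gM),\quad&T''[D,D]&=2\tr\big(g(\sigma Y^TY+MM^T+2M^2)\big).
\end{aligned}
\end{equation}
The squared singular values of $\xi$ are $|s_i|/(1+s_i)$, and therefore
\begin{equation}\label{Mbound}
|\tr M^2|\le|M|^2\le\frac{|\tau|}{1+\tau}|Y|^2,\qquad\tr(gMM^T)\le|\tau||Y|^2 .
\end{equation}

Because $t=H(\eta)$ is a critical point in \eqref{F},
\begin{equation}\label{F1}
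F'(\eta)=-\sigma H^{p-1}W'(\xi)=H^{p-2}W(\xi)\,\tilde g(\xi)\,\eta,\qquad\xi=\eta/H .
\end{equation}
Differentiating again and using \eqref{dt}, we get $F''=\sigma(-W''+p\kappa\,\Psi'\otimes H')$ on $\Sigma$. By \eqref{deriv} this means
\begin{equation}\label{F2}
\frac{F''[D,D]}W=|Y|^2+\sigma\big(\tr M^2-(\tr M)^2\big)+\sigma(p+T)\frac{(\Psi'\cdot D)^2}{\Psi'\cdot\xi}.
\end{equation}
If $D=e\otimes\zeta$, then $M$ has rank at most one, so the middle term vanishes. Also $|Y|^2=(\tilde ge\cdot e)(g\zeta\cdot\zeta)$. The symbol of $F'$ is a symmetric matrix, so \eqref{split} holds with
\[
A=H^{p-2}W\tilde g,\qquad b=g,\qquad k=\sigma p\kappa H^{p-2}\Psi',
\]
where $W,\tilde g,g,\Psi'$ are evaluated at $\eta/H$.

By homogeneity, $F''\xi=(p-1)F'$ and $F'\cdot\xi>0$. To prove $F''>0$ it is therefore enough to consider directions with $F'\cdot D=0$, that is, $\tr M=0$. If $\tau>0$, then \eqref{Mbound} shows that \eqref{F2} is at least $|Y|^2/(1+\tau)$.

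If $\tau<0$, then \eqref{tau} and $p>1$ give $|\tau|<\frac14$ and $2-p>6|\tau|-4\tau^2>5|\tau|$. Hence
\[
(p+T)\,\Psi'\cdot\xi=\sum_i|s_i|\big(2-p+|T|-2|s_i|\big)\ge4|\tau||T| .
\]
Since $\tr M=0$, we also have
\[
(p+T)^2(\Psi'\cdot D)^2=4\big(\tr((g-I)M)\big)^2\le4|\tau||T||M|^2 .
\]
So \eqref{F2} is at least $|Y|^2-2|M|^2\ge|Y|^2/3$. In both cases $F''>0$.

\subsubsection{The condition on the level sets}

For a smooth function $\Phi$ of $\xi$ define
\[
\cH_\Phi(D)=\Phi''[D,D]-2\sigma\,\Phi'\cdot(Dg\xi^TD).
\]
This is the Hessian of $\Phi$ on the Grassmannian, although we use only the formula. Replacing $D$ by $Dg\xi^TD$ replaces $M$ by $M^2$. So \eqref{deriv} and \eqref{Mbound} give
\begin{align*}
\cH_U(D)&=\sigma|Y|^2-\tr M^2\ge\frac\sigma{1+\tau}|Y|^2,\\
\cH_T(D)&=2\tr\big(g(\sigma Y^TY+MM^T)\big)\le2\sigma(1+2\tau)|Y|^2 .
\end{align*}
Since $\sigma/(p+T)\le\sigma/p$, we conclude that
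\begin{equation}\label{hess}
\cH_\Psi(D)=\cH_U(D)-\frac{\cH_T(D)}{p+T}+\frac{(T'\cdot D)^2}{(p+T)^2}\ge\sigma\Big(\frac1{1+\tau}-\frac{2(1+2\tau)}p\Big)|Y|^2 .
\end{equation}
The constant on the right is positive precisely by \eqref{tau}.

Let $\xi\in\Sigma$, and let $X\ne0$ be a symmetric array with $H'\cdot X_l=0$ for all $l$. Differentiating the identity $\Psi(\eta/H(\eta))=-\log\kappa$ twice gives $\Psi''[X_i,X_j]=(\Psi'\cdot\xi)H''[X_i,X_j]$. Next, $g'[X_l]=\sigma g(X_l^T\xi+\xi^TX_l)g$, and the symmetry of $X$ gives
\begin{align*}
\sum_{i,j,l}g'[X_l]_{ij}\,(\Psi'_l\cdot X_{ij})&=2\sigma\sum_{i,j,l,m,n}g_{im}g_{jn}(\xi_m\cdot X_{nl})(\Psi'_l\cdot X_{ij})\\
&=2\sigma\sum_{j,n}g_{jn}\,\Psi'\cdot(X_jg\xi^TX_n).
\end{align*}
With $D_m=\sum_j(g^{1/2})_{mj}X_j$ we therefore obtain from \eqref{hess}
\[
(\Psi'\cdot\xi)\,\cQ(\xi;X)=\sum_m\cH_\Psi(D_m)>0 .
\]
By compactness of $\Sigma\times\{|X|=1\}$ and homogeneity, \eqref{curv} holds for all $\eta\ne0$ with suitable constants. The same reasoning gives \eqref{ell}, \eqref{H} and \eqref{bounds} for $\eta\neq0$, with $\delta=\mu=0$.

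\subsubsection{Regularization and conclusion}

The construction applies to matrices of any size, and adding a zero row and a zero column does not change $F$. Let $\eta\oplus\eps\in\R^{(N+1)\times(d+1)}$ be the block diagonal matrix with blocks $\eta$ and $\eps>0$. The functions $F_\eps(\eta)=F(\eta\oplus\eps)$ and $H_\eps(\eta)=H(\eta\oplus\eps)$ are smooth, and $F_\eps'(0)=0$ by \eqref{F1}. Restrict \eqref{ell}--\eqref{curv} to vectors, matrices and arrays whose additional entries vanish. This gives the same conditions for $F_\eps'$ and $H_\eps$, with the upper left blocks of $A,b,k$, with $\delta=\mu=\eps$, and with constants independent of $\eps$. Since $F_\eps'\to F'$ locally uniformly, $F'$ is admissible.

If $\eta$ has two different non-zero singular values, then $F'(\eta)$ is not parallel to $\eta$, by \eqref{F1}. So for $N\ge2$ the level sets of $F$ are not spheres. Spheres are the only ellipsoids invariant under $O(N)\times O(d)$.

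Finally let $\tau\to\infty$, so that $p\to\infty$ and $p^{-1}\le\kappa\to0$. On $\Sigma$ we have $W\le\kappa$, so the largest singular value of $\xi$ tends to $1$ uniformly. In particular $T\ge1$ for large $\tau$, and $F=\kappa T/(p+T)$ lies between $(2p^2)^{-1}$ and $1$. Thus $F^{1/p}\to1$ uniformly on $\Sigma$, and (ii) is proved.\qed

\section{The proof of Theorem \ref{T4}}\label{p4}

\subsection{Necessity of the structure}

Fix $\eta\in\cO$ and write $\ell=H'(\eta)$ and $S(\zeta)=S(\eta;\zeta)$. The maximum principle has the following consequence.

\smallskip
\noindent$(*)$ \emph{If $P$ is a polynomial map with $\nabla P(0)=\eta$ and $\diver\cB(\nabla P)=O(|x|^2)$, then $H(\nabla P)$ does not have a non-degenerate local maximum at $0$.}
\smallskip

Indeed, $P_r(x)=(P(rx)-P(0))/r$ solves \eqref{sys} in $B_1$ up to an error $O(r^3)$ in $C^{0,1/2}$, and $P_r\to\eta x$ as $r\to0$. By the inverse function theorem for the Dirichlet problem, there is an exact solution $u=P_r+O(r^3)$ in $C^{2,1/2}(\overline{B_1})$. A non-degenerate maximum would give $H(\nabla u(0))\ge\max_{\partial B_1}H(\nabla u)+cr^2$ for small $r$. This proves $(*)$.

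For homogeneous cubic maps $\phi:\R^d\to\R^2$ put $\mathcal L\phi=\nabla\diver(\cB'(\eta)\nabla\phi)\in\R^{2\times d}$. We have $\mathcal L(e(\zeta\cdot x)^3)=6S(\zeta)e\otimes\zeta$, so $\mathcal L$ is onto. By $(*)$, applied to $P=\eta x+\phi$, the space
\[
\mathcal V=\{\nabla^2(\ell\cdot\nabla\phi):\mathcal L\phi=0\}\subset\R^{d\times d}_{sym}
\]
contains no negative definite matrix. By separation, $\mathcal V^\perp$ contains a positive semidefinite matrix $a\ne0$.

A symmetric matrix $a$ lies in $\mathcal V^\perp$ if and only if $a\cdot\nabla^2(\ell\cdot\nabla\phi)=m\cdot\mathcal L\phi$ for some $m\in\R^{2\times d}$ and all $\phi$. The maps $e(\zeta\cdot x)^3$ span the cubic maps, so this is equivalent to
\begin{equation}\label{mult}
S(\zeta)^Tm\zeta=(a\zeta\cdot\zeta)\,\ell\zeta\qquad\text{for all }\zeta .
\end{equation}
For our $a$ we have $m\ne0$ and $|m\zeta|\le C(a\zeta\cdot\zeta)/|\zeta|$. If $a\zeta_0=0$ for some $\zeta_0\ne0$, the linear map $m$ would vanish to second order at $\zeta_0$, which is impossible. So $a>0$, and the polynomial $a\zeta\cdot\zeta$ is irreducible over $\R$. Any other solution $(m_1,a_1)$ of \eqref{mult} satisfies $(a\zeta\cdot\zeta)m_1\zeta=(a_1\zeta\cdot\zeta)m\zeta$, and is therefore a multiple of $(m,a)$. Thus $\mathcal V=a^\perp$. Normalized by $\tr a=1$, the pair $(m,a)$ depends smoothly on $\eta$.

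By \eqref{mult}, $m$ and $\ell$ have the same kernel. Hence $m=A^{-T}\ell$ for a unique invertible matrix $A$. With $y=\ell\zeta$, identity \eqref{mult} reads
\[
y^T\big(A^{-1}S(\zeta)-(a\zeta\cdot\zeta)I\big)=0 .
\]
The linear forms $y_1,y_2$ are independent. So the matrix in brackets equals $y^\perp\otimes z^\perp=(y\cdot z)I-z\otimes y$ for a unique $z$ linear in $\zeta$, where $y^\perp=(-y_2,y_1)$. This is \eqref{split}, with $b\zeta\cdot\zeta=a\zeta\cdot\zeta+y\cdot z$ and $k\zeta=-Az$. The matrix $a$ is the one defined in Lemma~\ref{Lsub}. By \eqref{det}, $b$ is definite. On $\ker\ell\ne\{0\}$ we have $b\zeta\cdot\zeta=a\zeta\cdot\zeta$ and $S(\zeta)=(b\zeta\cdot\zeta)A$. So $b$ and $A$ are positive definite.

Now let $\sum b_{ij}X_{ij}=0$ and $H'\cdot X_l=0$ for all $l$. Put $P=\eta x+\frac12\sum X_{ij}x_ix_j+\phi$ and $\lambda=H(\nabla P)$. By \eqref{split}, $\diver\cB(\nabla P)$ vanishes at $0$. Since $\mathcal L$ is onto, we can choose $\phi$ so that it is $O(|x|^2)$. Then $\nabla\lambda(0)=0$, and \eqref{bochner} gives $a\cdot\nabla^2\lambda(0)=\cQ(\eta;X)$. Adding elements of $\ker\mathcal L$ to $\phi$ changes $\nabla^2\lambda(0)$ by arbitrary elements of $a^\perp$. We can therefore arrange that $\nabla^2\lambda(0)=\cQ(\eta;X)I$. By $(*)$, $\cQ(\eta;X)\ge0$. This proves (i).

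\subsection{The invariant homogeneous integrands}

Let $\eta$ have rank two and put $Z=\eta\eta^T$. By invariance, $F=f(Z)$ and $H=h(Z)$ with $f,h$ smooth on the positive definite $2\times2$ matrices. Set $A=2\nabla f$ and $L=2\nabla h$, so that $F'=A\eta$ and $H'=L\eta$. With $w=\eta\zeta$ and $Y=e\otimes w+w\otimes e$,
\[
S(\zeta)e\cdot e=|\zeta|^2Ae\cdot e+\nabla^2f[Y,Y].
\]
Taking $\zeta\in\ker\eta$ shows that $A$ is comparable to $|\eta|^{p-2}I$. The same argument for $H^2$ gives $L>0$, so part (i) applies.

The choice $\zeta\in\ker\eta$ also shows that the matrix $A$ in \eqref{split} is a multiple of the present $A$. Since $S$ is symmetric and $H'$ has rank two, $k=\chi H'$ for a scalar $\chi$. Hence $\nabla^2f[Y,Y]-\chi(Lw\cdot e)^2$ is the product of $Ae\cdot e$ and a function of $w$. This expression is symmetric in $e$ and $w$, so it equals $\gamma(Ae\cdot e)(Aw\cdot w)$ for a scalar $\gamma$. The matrices $Y$ of the above form fill an open set. Therefore, for all symmetric $Y$,
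\[
\nabla^2f[Y,Y]=\gamma\Big(\tfrac12\tr(AYAY)-\tfrac14(A\cdot Y)^2\Big)+\tfrac\chi4(L\cdot Y)^2 .
\]

We integrate this identity on the connected surface $\Sigma=\{Z>0:h(Z)=1\}$. There $df=\frac12A\cdot dZ$ and $dA=\gamma(A\,dZ\,A-A\,df)$, that is,
\[
d(A^{-1})=-\gamma\vartheta,\qquad\vartheta:=dZ-A^{-1}df .
\]
The form $\vartheta$ is injective on each tangent plane of $\Sigma$, because $L\cdot A^{-1}>0$. In particular $\gamma$ is smooth on $\Sigma$. Since $d\vartheta=-\gamma\,df\wedge\vartheta$, the identity $d(\gamma\vartheta)=0$ becomes $(d\gamma-\gamma^2df)\wedge\vartheta=0$. By injectivity, $d\gamma=\gamma^2df$. So $\gamma$ vanishes either identically or nowhere.

If $\gamma\equiv0$, then $A$ and $f-\frac12A\cdot Z$ are constant on $\Sigma$, while $A\cdot Z=pf$ by homogeneity. For $p=2$ this gives $f=\frac12A\cdot Z$. For $p\ne2$ it shows that $f$ and $A\cdot Z$ are constant on $\Sigma$. In both cases $F=c(A\eta\cdot\eta)^{p/2}$ with a constant matrix $A$, which is the first alternative.

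Otherwise $1/\gamma=c_0-f$ for a constant $c_0$, and $d(A^{-1}/\gamma)=-dZ$. Thus there is a constant matrix $Z_0$ with
\begin{equation}\label{Z0}
Z_0-Z=(c_0-f)A^{-1}\qquad\text{on }\Sigma .
\end{equation}
It follows that $d\log|c_0-f|=\frac12d\log\det(Z_0-Z)$. So on $\Sigma$ the function $f$ agrees with $c_0-c_1\sqrt{\det(Z_0-Z)}$ for some constant $c_1$. By \eqref{Z0}, their full gradients agree there as well.

It remains to normalize $Z_0$. If $\gamma>0$, then $Z_0>Z>0$. Suppose that $\gamma<0$. Given a unit vector $e$, let $Z\in\Sigma$ tend to a matrix $Z_*$ of rank one with $Z_*e=0$, and let $t_*\ge0$ be the limit of $f-c_0$. Since $A$ is comparable to $I$ on $\Sigma$, identity \eqref{Z0} gives $Z_0e\cdot e\le-ct_*$. In particular $Z_0\le0$. If $t_*=0$, then $Z_0=Z_*$, which contradicts $Z_0\le0$. Hence $Z_0<0$.

A linear change of the unknown now makes $Z_0=\sigma I$ with $\sigma=\sgn\gamma$. On $\{H=1\}$ the functions $F$ and $c(\kappa-W)$ then agree to first order, for suitable $c$ and $\kappa$. Homogeneity gives the stated formula, and Euler's identity $F'\cdot\eta=pF$ says that $t=H(\eta)$ is a critical point.\qed

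\section{Appendix}

The following lemma is the usual linearization argument. We include it to show that the constants do not depend on $\delta$ and $\mu$.

\begin{Le}\label{Leps}
There is $\eps_1>0$, depending only on the data, with the following property. Let $\cB$ be smooth admissible, and let $u$ be a smooth solution of \eqref{sys} in $B_r$ with $H(\nabla u)\le M$. If $H(\mean{\nabla u}_{B_r})\ge M/2$ and $E(0,r)\le\eps_1M^2$, then $E(0,\rho)\le C(\rho/r)M^2$ for all $\rho\le r$.
\end{Le}

\begin{proof}
By \eqref{scal} we may take $M=1$, and we then divide $\cB$ by $(\delta+1)^{p-2}$. The gradient $\nabla u$ and its means lie in $\mathcal K=\{|\eta|\le1/\alpha_0\}$. Let $\xi\in\mathcal K$ satisfy $H(\xi)\ge\frac14$. Since $\mu\le\delta$, we have $\delta+|\xi|\ge c$. So $\delta+|\xi|+|\eta|$ is comparable to $\delta+1$ for all $\eta\in\mathcal K$. Hence $\cB'(\xi)$ is uniformly elliptic and bounded, and \eqref{mono} holds for $\eta\in\mathcal K$ with the weight replaced by $1$. Moreover,
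\begin{equation}\label{taylor}
|\cB(\eta)-\cB(\xi)-\cB'(\xi)(\eta-\xi)|\le C|\eta-\xi|^2\qquad(\eta\in\mathcal K).
\end{equation}
For small $|\eta-\xi|$ this follows from the bound on $\cB''$ in \eqref{bounds}, and otherwise from \eqref{mono}.

Suppose that $\xi=\mean{\nabla u}_{B_\rho}$ satisfies $H(\xi)\ge\frac14$. Then $\tilde u=u-\xi x$ solves a system with quadratic coercivity and linear growth. Caccioppoli's inequality and Gehring's lemma \cite[Chapter~V]{Gi} provide $\beta\in(0,1]$ such that
\[
\dashint_{B_{\rho/2}}|\nabla\tilde u|^4\le C\dashint_{B_{\rho/2}}|\nabla\tilde u|^{2+2\beta}\le CE(0,\rho)^{1+\beta}.
\]
Let $h$ solve $\diver(\cB'(\xi)\nabla h)=0$ in $B_{\rho/2}$ with $h=\tilde u$ on the boundary. By \eqref{taylor}, the mean of $|\nabla\tilde u-\nabla h|^2$ over $B_{\rho/2}$ is at most $CE(0,\rho)^{1+\beta}$. The interior estimates for $h$ give, for $\theta\le\frac14$,
\[
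E(0,\theta\rho)\le C\big(\theta^2+\theta^{-d}E(0,\rho)^\beta\big)E(0,\rho).
\]
Choose $\theta$, and then $\eps_1$, so that the right-hand side is at most $\theta E(0,\rho)$ whenever $E(0,\rho)\le\eps_1$. We iterate this with $\rho=\theta^jr$. The means move in total by at most $\theta^{-d/2}\sum_j(\theta^j\eps_1)^{1/2}$. Since $H$ is Lipschitz, the condition $H(\xi)\ge\frac14$ persists if $\eps_1$ is small. Hence $E(0,\theta^jr)\le\theta^j\eps_1$ for all $j$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} M.~Bul\'\i\v cek and J.~Frehse, \emph{$C^\alpha$-regularity for a class of non-diagonal elliptic systems with $p$-growth}, Calc. Var. Partial Differential Equations \textbf{43} (2012), 441--462.

\bibitem{BF25} M.~Bul\'\i\v cek and J.~Frehse, \emph{$\mathcal C^\alpha$-regularity for nonlinear non-diagonal parabolic systems}, arXiv:2512.01122.

\bibitem{BKKM} M.~Bul\'\i\v cek, M.~Kalousek, P.~Kaplick\'y, and V.~M\'acha, \emph{Gradient $L^q$ theory for a class of non-diagonal nonlinear elliptic systems}, arXiv:1708.06659.

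\bibitem{CP} L.~A. Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. \textbf{51} (1998), 1--21.

\bibitem{CE} M.~Chipot and L.~C. Evans, \emph{Linearisation at infinity and Lipschitz estimates for certain problems in the calculus of variations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{102} (1986), 291--303.

\bibitem{DE} L.~Diening and F.~Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. \textbf{20} (2008), 523--556.

\bibitem{DSV} L.~Diening, B.~Stroffolini, and A.~Verde, \emph{Everywhere regularity of functionals with $\varphi$-growth}, Manuscripta Math. \textbf{129} (2009), 449--481.

\bibitem{Gi} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

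\bibitem{HL} Q.~Han and F.~Lin, \emph{Elliptic partial differential equations}, 2nd ed., Amer. Math. Soc., 2011.

\bibitem{HJW} S.~Hildebrandt, J.~Jost, and K.-O. Widman, \emph{Harmonic mappings and minimal submanifolds}, Invent. Math. \textbf{62} (1980), 269--298.

\bibitem{Iw} T.~Iwaniec, \emph{Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators}, Studia Math. \textbf{75} (1983), 293--312.

\bibitem{JX} J.~Jost and Y.~L. Xin, \emph{Some aspects of the global geometry of entire space-like submanifolds}, Results Math. \textbf{40} (2001), 233--245.

\bibitem{Koch} L.~Koch, \emph{Regularity for quasilinear vectorial elliptic systems through an iterative scheme with numerical applications}, arXiv:2104.09114.

\bibitem{Kosh} A.~Koshelev, \emph{Regularity problem for quasilinear elliptic and parabolic systems}, Lecture Notes in Math., vol. 1614, Springer, 1995.

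\bibitem{KM} J.~Kristensen and G.~Mingione, \emph{The singular set of minima of integral functionals}, Arch. Ration. Mech. Anal. \textbf{180} (2006), 331--398.

\bibitem{LU} O.~A. Ladyzhenskaya and N.~N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{Mi} G.~Mingione, \emph{Regularity of minima: an invitation to the dark side of the calculus of variations}, Appl. Math. \textbf{51} (2006), 355--426.

\bibitem{Ne} J.~Ne\v cas, \emph{Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity}, Theory of nonlinear operators (Berlin, 1975), Akademie-Verlag, 1977, 197--206.

\bibitem{Ok} J.~Ok, \emph{Regularity of elliptic systems with Uhlenbeck structure}, arXiv:2611.08635.

\bibitem{RV} E.~A. Ruh and J.~Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. \textbf{149} (1970), 569--573.

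\bibitem{Sh} Z.~Shen, \emph{Periodic homogenization of elliptic systems}, Birkh\"auser, 2018.

\bibitem{SY} V.~\v Sver\'ak and X.~Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002), 15269--15276.

\bibitem{To} P.~Tolksdorf, \emph{Everywhere-regularity for some quasilinear systems with a lack of ellipticity}, Ann. Mat. Pura Appl. (4) \textbf{134} (1983), 241--266.

\bibitem{Uh} K.~Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. \textbf{138} (1977), 219--240.

\end{thebibliography}

\end{document}
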